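# Spherical representations of the infinite-dimensional unitary group over a Banach ∗-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harmonic analysis on $U(\infty)$ rests on the Edrei–Voiculescu theorem, which lists the irreducible spherical representations of the pair $(U(\infty)\times U(\infty),U(\infty))$. This is the case $A=\mathbb C^2$ of a problem that makes sense for any unital Banach ∗-algebra $A$: find the irreducible representations of the infinite unitary group over $A$ that have a vector fixed by the scalar matrices.

We solve this problem for every $A$. The local projective representations of this kind correspond bijectively to triples formed by a 2-summable Fredholm module, an indefinite analog of such a module, and a derivation into a Hilbert bimodule. Each representation is realized by free fermions and free bosons.

For C\*-algebras we obtain an explicit list of all extreme spherical functions. It gives the spherical dual of $(U(\infty)^n,\operatorname{diag}U(\infty))$ for all $n$, and the extreme characters of the connected infinite unitary group over an arbitrary unital C\*-algebra.

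**Contents**

Introduction
1. Spherical representations
2. Fredholm data and Fock representations
3. Smoothness of the spherical vector
4. The trace and its positivity
5. Recovering the Fredholm datum
6. Proof of the classification theorem
7. The case of a C\*-algebra
8. Two extensions of Voiculescu's formula
9. Conclusion: harmonic analysis over an algebra

References

## Introduction

### (a) Preface

A problem of harmonic analysis can be posed only when the relevant irreducible representations are known. For $U(\infty)$, Olshanski [Ol2] takes them from the Edrei–Voiculescu theorem. It says that the extreme characters are the functions

$$\chi(U)=\prod_{u}e^{\gamma^+(u-1)+\gamma^-(u^{-1}-1)}\prod_{i}\frac{1+\beta_i^+(u-1)}{1-\alpha_i^+(u-1)}\,\frac{1+\beta_i^-(u^{-1}-1)}{1-\alpha_i^-(u^{-1}-1)}.\tag{0.1}$$

Here $u$ runs over the eigenvalues of $U$. The parameters are nonnegative and summable, and $\beta_i^++\beta_j^-\le1$. The spectral measures found in [BO] live on this parameter set.

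The usual proofs go through totally positive sequences or through the asymptotics of Schur functions. Both routes use the fact that a double coset of $U(\infty)\times U(\infty)$ modulo the diagonal is described by the eigenvalues of one matrix. This fails already for three copies of $U(\infty)$, where a double coset is a pair of unitary matrices up to simultaneous conjugation.

We determine the spherical dual of the unitary group with entries in an arbitrary Banach ∗-algebra. The three kinds of factors in (0.1) survive, no fourth kind appears, and the numerical parameters are replaced by modules over the algebra.

### (b) The groups

Let $A$ be a unital Banach ∗-algebra. Let $G=G(A)$ be the union of the connected unitary groups of the algebras $\operatorname{Mat}(N,A)$, and let $K=U(\infty)$ be the subgroup of matrices with scalar entries.

| $A$ | $G$ |
|---|---|
| $\mathbb C^2$ | $U(\infty)\times U(\infty)$, the group of [Ol2] |
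| $\mathbb C^n$ | $U(\infty)^n$ |
| $\operatorname{Mat}(n,\mathbb C)$ | $U(n\infty)$ |
| $C^1(M)$, $M$ a compact manifold | the connected gauge group with values in $U(\infty)$ |
| $B\oplus B$ | $G(B)\times G(B)$, which governs the characters of $G(B)$ |

### (c) The classification theorem

A *Fredholm datum* over $A$ has three components:

- a ∗-representation of $A$ with a projection that commutes with it modulo Hilbert–Schmidt operators;
- the same structure in a space with an indefinite inner product;
- a derivation of $A$ into a Hilbert bimodule.

Second quantization turns a datum $\omega$ into a projective representation $T_\omega$ of $G$ with a $K$-stable line. Our main result is Theorem 2.5:

*The map $\omega\mapsto T_\omega$ is a bijection from reduced Fredholm data onto irreducible local spherical projective representations of $(G,K)$.*

Locality means that matrices supported on disjoint sets of indices act by commuting operators. It is automatic for linear representations. No smoothness or positive energy condition is assumed.

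### (d) Explicit formulas

For a C\*-algebra the theorem becomes a list of functions (Theorem 7.1). For $U(\infty)^n$ the list is in Theorem 8.1. A typical member is

$$\frac{\det(B_1\otimes U_1+\dots+B_n\otimes U_n)}{(\det U_1)^m},$$

where the $B_i$ are nonnegative $m\times m$ matrices with sum $1$. When $n=2$ they commute, and their eigenvalues give the parameters $\beta$ of (0.1). When $n\ge3$ they need not commute.

Theorem 8.2 lists the extreme characters of $G(A)$ for every unital C\*-algebra. The parameters $\alpha,\beta$ become attached to finite-dimensional representations of $A$, and $\gamma^\pm$ become traces on $A$.

### (e) The method

Each projection over $A$ gives a copy of the pair $(U(\infty)\times U(\infty),U(\infty))$ in $(G,K)$. Formula (0.1), applied to all these copies, shows that the spherical vector is smooth. Its moments are then encoded by a trace on the algebra obtained from $A$ by adjoining one idempotent.

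Positivity turns a corner of this algebra into a Hilbert space with a bounded ternary product. Such a space splits into spaces of Hilbert–Schmidt operators and a part with zero product. Positivity on the symmetric groups forces each space of operators to have an integer multiplicity. These pieces form the Fredholm datum.

### (f) Earlier work

The characters (0.1) are due to Voiculescu [Vo]. Completeness of the list follows from Edrei's theorem [Ed], as Boyer [Boy] and Vershik and Kerov [VK] observed; see also [OO]. The Fock constructions and the multiplicativity principle belong to Olshanski's theory [Ol1].

Neretin [Ner2] established sphericity and multiplicativity for a large class of nonsymmetric pairs, including ours for finite-dimensional C\*-algebras. Nessonov [Nes] classified spherical representations for products of the noncompact groups $GL(\infty)$. Enomoto and Izumi [EI] found the characters of unitary groups of simple AF algebras and of certain factors. We know of no earlier classification for $U(\infty)^n$ with $n\ge3$, or for general $A$.

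Three ideas in the proof are borrowed. The integrality argument follows Okounkov's treatment of the infinite symmetric group [Ok]. The link between positive traces on free products and Fredholm modules is due to Connes and Cuntz [CC]. The splitting of the ternary product is a version of Ambrose's theorem on $H^*$-algebras [Am].

## 1. Spherical representations

Throughout, $A$ is a unital complex Banach algebra with a continuous involution $*$. Hilbert adjoints are denoted by $\dagger$, and inner products are linear in the first argument.

Put $A_N=\operatorname{Mat}(N,A)$ and $A_\infty=\bigcup A_N$. The matrix with the single entry $a$ in position $(i,j)$ is $E_{ij}(a)$. A self-adjoint $a\in A_N$ of small norm can be written as

$$a=\tfrac12(u+u^*),\qquad u=a+i\sqrt{1-a^2}\ \text{ unitary}.\tag{1.1}$$

Thus unitaries span $A_N$.

Let $G(N)$ be the group generated by the elements $e^{iX}$, $X=X^*\in A_N$, with the norm topology. Put $G=\bigcup G(N)$. For a finite set $I$ of indices, $G(I)$ is the corresponding subgroup acting on those indices.

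**Definition 1.1.** A *projective representation* of $G$ is a homomorphism $T:G\to PU(H)$ whose action on Hilbert–Schmidt operators is strongly continuous on each $G(N)$. It is *local* if operators representing $G(I)$ and $G(J)$ commute whenever $I\cap J=\varnothing$. It is *spherical* if a cyclic unit vector $\xi$ spanning a $K$-stable line is given. Equivalences must preserve this line.

We lift $K$ so that it fixes $\xi$, and we write $\langle u\rangle=(u\xi,\xi)$.

**Definition 1.2.** A *spherical function* is a normalized, positive definite, $K$-biinvariant function on $G$ that is continuous on each $G(N)$.

These are the functions $\psi(g)=\langle T(g)\rangle$ of linear representations with a cyclic $K$-fixed unit vector. A positive definite function dominated by $\psi$ is again biinvariant. Hence $\psi$ is extreme if and only if $T$ is irreducible.

**Proposition 1.3.** *A local spherical projective representation is irreducible if and only if*

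$$\langle uv\rangle=\langle u\rangle\langle v\rangle\tag{1.2}$$

*whenever $u$ and $v$ represent elements of $G(I)$ and $G(J)$ with $I\cap J=\varnothing$.*

*Proof.* Let $\Pi$ project onto the $K$-fixed vectors, and let $u,v$ represent elements of $G(N)$. Divide the indices into blocks of length $N$, numbered $0,1,2,\dots$. Let $v_n$ be the conjugate of $v$ by the exchange of blocks $0$ and $n$. By locality, block permutations permute the $v_n$, and $v_n$ commutes with $U(M)$ when $nN\ge M$.

Let $\eta=\Pi\eta$. The vectors $v_n\eta$ have equal norms and equal pairwise inner products, so their arithmetic means converge. The limit is $K$-fixed. Since $\Pi v_n\eta=\Pi v\eta$, it equals $\Pi v\eta$. The vector $\Pi uv_n\eta$ does not depend on $n\ge1$, and therefore

$$\Pi u\Pi v\Pi=\Pi uv_1\Pi=\Pi u_1v\Pi=\Pi vu_1\Pi=\Pi v\Pi u\Pi.$$

If $T$ is irreducible, these commuting operators act irreducibly on $\Pi H$. Then $\Pi$ has rank one and (1.2) follows.

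Conversely, (1.2) gives $\langle u\Pi v\rangle=\langle u\rangle\langle v\rangle$, so $\Pi H=\mathbb C\xi$. An operator commuting with $T$ then acts on the cyclic vector $\xi$ by a scalar, and so is scalar. ∎

We call (1.2) *multiplicativity*. It identifies the cyclic subspace of $G(I)\times G(J)$ with the tensor product of the cyclic subspaces of the two factors.

## 2. Fredholm data and Fock representations

Let $\tilde A$ be the ∗-algebra obtained from $A$ by freely adjoining a self-adjoint idempotent $Q$. Put

$$P=1-Q,\qquad\mathcal M=P\tilde AQ.$$

The space $\mathcal M$ is spanned by the *words* $Pa_1Pa_2\cdots Pa_kQ$. It is closed under the product $xy^*z$.

**Definition 2.1.** A *Fredholm module of sign* $\kappa=\pm1$ consists of a Hilbert space $V=V^+\oplus V^-$, whose two projections are denoted by $P$ and $Q$, and a continuous unital homomorphism $\pi:A\to B(V)$. We require that

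$$\pi(a^*)=J\pi(a)^\dagger J,\qquad J=P+\kappa Q,$$

and that $a\mapsto P\pi(a)Q$ be continuous with values in the Hilbert–Schmidt operators.

The map $\pi$ extends to $\tilde A$, and $\pi(x^*)=\kappa\pi(x)^\dagger$ for $x\in\mathcal M$. The module is *reduced* if the ranges of the operators $\pi(x)$ and $\pi(x)^\dagger$, $x\in\mathcal M$, span a dense subspace.

**Definition 2.2.** A *Hilbert bimodule* is a Hilbert space $\Gamma$ with commuting unital left and right ∗-actions of $A$. A *derivation* is a continuous linear map $\delta:A\to\Gamma$ with $\delta(ab)=a\delta(b)+\delta(a)b$.

The assignments

$$a\mapsto\begin{pmatrix}a&\delta(a)\\0&a\end{pmatrix},\qquad Q\mapsto\begin{pmatrix}0&0\\0&1\end{pmatrix}$$

define a homomorphism on $\tilde A$. Its upper right corner is a map $\mathcal M\to\Gamma$, again denoted by $\delta$, which vanishes on all products $xy^*z$. The derivation is *reduced* if $\delta(\mathcal M)$ is dense.

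**Definition 2.3.** A *Fredholm datum* $\omega=(\pi_F,\pi_B,\delta)$ consists of a module of sign $+1$, a module of sign $-1$, and a derivation. Let $\Omega(A)$ be the set of unitary equivalence classes of data whose three components are reduced.

A datum defines a form on $\mathcal M$:

$$(x,y)_\omega=\operatorname{Tr}\pi_F(y)^\dagger\pi_F(x)+\operatorname{Tr}\pi_B(y)^\dagger\pi_B(x)+(\delta x,\delta y).\tag{2.1}$$

Discarding the nonreduced parts does not change this form.

We use the following standard facts about second quantization; see [CR], [La], [Ner1], [Gu].

- For a Fredholm module, take the Fock space over $(V^+\otimes\ell^2)\oplus\overline{V^-\otimes\ell^2}$. It is antisymmetric for $\kappa=1$ and symmetric for $\kappa=-1$. For $g\in G$, the operator $\pi(g)$ preserves $J$ and has Hilbert–Schmidt off-diagonal blocks. Its Bogoliubov transformation is therefore unitarily implemented, and the implementers form a projective representation. The generator $\hat X$ of $e^{itX}$ is the normally ordered quadratic expression with matrix $\pi(X)$.

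- For a derivation, take the symmetric Fock space over the square-summable matrices with entries in $\Gamma$. The affine isometries $v\mapsto gvg^{-1}+\delta(g)g^{-1}$ act projectively on it. The generator $\hat X$ is the sum of the second quantization of $\operatorname{ad}X$, the creation operator of $\delta(X)$, and the annihilation operator of $\delta(X^*)$.

- In each case $\hat X$ changes the particle number by at most two and has norm $O(n+1)$ on $n$-particle vectors. Finite-particle vectors are therefore analytic for $\hat X$.

Let $T_\omega$ be the cyclic part, generated by the vacuum $\xi_\omega$, of the tensor product of the three representations. The vacuum line is $K$-stable. For disjoint $I,J$, the groups $G(I),G(J)$ act by commuting operators and excite disjoint sets of modes. Thus $T_\omega$ is local and satisfies (1.2), so it is irreducible.

Extend forms on $\mathcal M$ to matrices by summing over the entries. Put

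$$\varepsilon_{rs}=P\quad(r<s),\qquad\varepsilon_{rs}=-Q\quad(r\ge s).$$

**Lemma 2.4.** *In $T_\omega$, with $(\cdot,\cdot)=(\cdot,\cdot)_\omega$,*

$$\langle\hat X_1\cdots\hat X_m\rangle=\sum_\sigma\prod_{(r_1\dots r_k)}\bigl(PX_{r_2}\varepsilon_{r_2r_3}X_{r_3}\cdots\varepsilon_{r_{k-1}r_k}X_{r_k}Q,\;PX_{r_1}^*Q\bigr).\tag{2.2}$$

*The sum is over permutations $\sigma\in S_m$ without fixed points. The product is over the cycles of $\sigma$, each written with its smallest element first.*

*Proof.* Cumulants add in tensor products, so we may treat the components separately.

For a Fredholm module, Wick's theorem assigns to a cycle the weight $-\kappa\operatorname{Tr}\pi(X_{r_1}\varepsilon_{r_1r_2}\cdots X_{r_k}\varepsilon_{r_kr_1})$. The first $\varepsilon$ is $P$ and the last is $-Q$, which gives (2.2).

For a derivation, the cumulant of order $k\ge2$ is $(\operatorname{ad}X_2\cdots\operatorname{ad}X_{k-1}\,\delta X_k,\ \delta X_1^*)$. In (2.2) only the cycles that rise to their maximum and then fall contribute. They are exactly the terms obtained by expanding these commutators. ∎

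**Theorem 2.5.** *The map $\omega\mapsto(T_\omega,\xi_\omega)$ is a bijection from $\Omega(A)$ onto the equivalence classes of irreducible local spherical projective representations of $(G,K)$.*

The proof occupies §§3–6.

**Example 2.6.** Let $A=C^1(S^1)$. The space $L^2(S^1)$ with a Hardy projection is a module of sign $+1$, and it gives the level one vacuum representation of the loop group. The derivation $a\mapsto a'$ gives the energy representation.

## 3. Smoothness of the spherical vector

The only facts we take from the classical case are Theorems 1.3 and 8.1 of [Ol2]. The first says that the extreme characters of $U(\infty)$ have the form (0.1). The second implies that the sum of all the parameters depends continuously on the character, for uniform convergence on each $U(M)$.

**Proposition 3.1.** *Let $R$ be an irreducible linear representation with a $K$-fixed unit vector $\eta$. For self-adjoint $X\in A_\infty$, let $dR(X)$ be the self-adjoint generator of $R(e^{itX})$. Then all vectors $dR(X_1)\cdots dR(X_m)\eta$ are defined. On their span, $dR$ extends to a complex linear representation of the Lie algebra $A_\infty$. For each $v$ in this span, $X\mapsto dR(X)v$ is continuous on every $A_N$.*

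*Proof.* Let $\psi$ be the spherical function of $R$.

*Step 1: projections.* Let $p=p^*=p^2\in A_N$. The homomorphism

$$(U_1,U_2)\mapsto U_1\otimes p+U_2\otimes(1-p)$$

maps $U(\infty)\times U(\infty)$ into $G$ and the diagonal into $K$. The pullback of $\psi$ is multiplicative. By Proposition 1.3 it corresponds to an extreme character $\chi_p$, which depends continuously on $p$.

When $p$ ranges over a compact set, the parameters of $\chi_p$ have bounded sum. By (0.1), the restrictions of $\chi_p$ to $U(1)$ extend to a common annulus with a common bound. Their Laurent coefficients are the squared norms of the Fourier coefficients of $t\mapsto R(e^{itp})\eta$. These Fourier coefficients therefore decay exponentially, uniformly in $p$.

For projections $p_1,\dots,p_m$, consider the function

$$(t_1,\dots,t_m)\mapsto R(e^{it_1p_1})\cdots R(e^{it_mp_m})\eta$$

on the torus. As a function of $t_j$ alone, it is a fixed unitary applied to $R(e^{it_jg^{-1}p_jg})\eta$, where $g$ is the product of the later exponentials. The projections $g^{-1}p_jg$ form a compact set. Hence the multiple Fourier coefficients decay exponentially in each index, with uniform constants, and the function is smooth. In particular, $dR(p_1)\cdots dR(p_m)\eta$ is defined.

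*Step 2: sums.* Let $v$ lie in the domains of $dR(X)$ and $dR(Y)$. Put $\gamma_n=e^{iX/n}e^{iY/n}$. Then

$$n\bigl(R(\gamma_n)v-v\bigr)\to w:=i\,dR(X)v+i\,dR(Y)v.$$

Telescoping and the Trotter formula in $A_N$ give

$$R(e^{it(X+Y)})v-v=\int_0^tR(e^{is(X+Y)})w\,ds.$$

So $v$ is in the domain of $dR(X+Y)$, and $dR(X+Y)v=dR(X)v+dR(Y)v$.

*Step 3: arbitrary elements.* Let $a\in A_N$ be self-adjoint. Then $a\oplus(-a)$ is a real linear combination of projections in $A_{2N}$. Indeed, it is $K$-conjugate to $\left(\begin{smallmatrix}0&a\\a&0\end{smallmatrix}\right)$. For small $a$, (1.1) shows that this matrix equals $p_u+p_{u^*}-1$, where $p_u=\frac12\left(\begin{smallmatrix}1&u^*\\u&1\end{smallmatrix}\right)$.

By multiplicativity, the spectral measure of $dR(a\oplus(-a))$ in the state $\eta$ is the law of the difference of two independent copies of $dR(a)$. It has finite variance by Steps 1 and 2. Hence $\eta$ lies in the domain of $dR(a)$.

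Fix $N$. Call a vector *elementary* if it has the form

$$dR(p_1)\cdots dR(p_k)\,dR(b_1)\cdots dR(b_l)\,\eta.$$

Here the $p_j$ are projections supported on a set $I\supset\{1,\dots,N\}$, each $b_j$ is self-adjoint and supported on a set $J_j$, and $I,J_1,\dots,J_l$ are pairwise disjoint. These vectors are defined, because the cyclic subspace of $G(I)\times\prod G(J_j)$ is a tensor product.

Given $a\in A_N$, let $b$ be a copy of $a$ on a new set of indices. Write $a=(a-b)+b$, where $a-b$ is a combination of projections. By Step 2, $dR(a)$ maps an elementary vector to a combination of elementary vectors. This proves the first assertion and linearity.

*Step 4: continuity and commutators.* The seminorm

$$X\mapsto\|dR(X)v\|=\sup_{t>0}t^{-1}\|R(e^{itX})v-v\|$$

is lower semicontinuous on a Banach space, so it is continuous. For $v,w$ in our span,

$$\bigl(R(e^{itX})v,\ dR(e^{itX}Ye^{-itX})w\bigr)=\bigl(R(e^{itX})dR(Y)v,\ w\bigr).$$

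Differentiation at $t=0$ gives the commutation relation. ∎

For the rest of §§3–5, $(T,\xi)$ is an irreducible local spherical projective representation.

**Proposition 3.2.** *Each one-parameter group $T(e^{itX})$ has a lift $e^{it\hat X}$ with $\langle\hat X\rangle=0$. These generators preserve a common subspace $\mathcal D\ni\xi$. On it they extend complex linearly in $X$ and satisfy*

$$[\hat X,\hat Y]=\widehat{[X,Y]}+\langle[\hat X,\hat Y]\rangle.\tag{3.1}$$

*The map $X\mapsto\hat X\xi$ is continuous on each $A_N$.*

*Proof.* Let $R$ be the action of $G$ on Hilbert–Schmidt operators, and let $\Pi$ be the projection onto $\xi$. The spherical function of $\Pi$ is $|\langle T(g)\rangle|^2$, which is multiplicative. So Proposition 3.1 applies to its cyclic subspace.

Let $\mathcal S$ be the algebra generated by the operators $dR(X_1)\cdots dR(X_m)\Pi$. By the Leibniz rule, the $dR(X)$ act on $\mathcal S$ by derivations and satisfy the same relations.

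A projective one-parameter group has a unitary lift [Ba]. The variance argument of Step 3 shows that $\xi$ is in the domain of its generator, which we can therefore normalize to have mean zero. For $S\in\mathcal S$, differentiate the identity $e^{it\hat X}S\xi=(R(e^{itX})S)\,e^{it\hat X}\xi$. This gives

$$\hat XS\xi=(dR(X)S)\xi+S\hat X\xi,\qquad\hat X\xi=(dR(X)\Pi)\xi.$$

Thus $\mathcal D=\mathcal S\xi$ is invariant, and linearity and continuity follow. The operator $[\hat X,\hat Y]-\widehat{[X,Y]}$ commutes with $\mathcal S$. It commutes in particular with $\Pi$, so it acts by a scalar on $\xi$ and hence on $\mathcal D$. ∎

The moments $\langle\hat X_1\cdots\hat X_m\rangle$ are invariant under simultaneous conjugation by $K$. They factor over disjoint sets of indices. Also $\hat Y\xi=0$ for every scalar matrix $Y$.

## 4. The trace and its positivity

**Proposition 4.1.** *There is a sesquilinear form on $\mathcal M$ with the following properties.*

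(i) *For $b\in P\tilde AP$ and $c\in Q\tilde AQ$,*

$$(bx,y)=(x,b^*y),\qquad(xc,y)=(x,yc^*),\qquad(xy^*z,w)=(zw^*x,y).$$

(ii) *The moments of $T$ are given by* (2.2).

(iii) *For every $m$, the following kernel on $S_m\times\mathcal M^m$ is positive definite:*

$$\bigl((\sigma,x),(\sigma',y)\bigr)\mapsto\prod_{(r_1\dots r_k)}(-1)^{k-1}\bigl(x_{r_1}y_{r_2}^*x_{r_2}\cdots y_{r_k}^*x_{r_k},\ y_{r_1}\bigr).\tag{4.1}$$

*The product is over the cycles of $\sigma'^{-1}\sigma$.*

The proof is divided into three lemmas and a final limiting argument. We first remove the scalar term in (3.1). Let $A'$ be the tensor algebra of the vector space $A$, with its natural involution and its surjection onto $A$. For a matrix $X$ over $A'$, let $\hat X$ be the operator attached to its image.

**Lemma 4.2.** *There is a linear functional $\ell$ on $A'$, with $\ell(1)=0$, such that*

$$X^\circ=\hat X+\sum_i\ell(X_{ii})$$

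*defines a representation of the Lie algebra $A'_\infty$.*

*Proof.* By $K$-invariance, the scalar in (3.1) for $X=M\otimes a$ and $Y=M'\otimes b$ is a combination of $\operatorname{tr}MM'$ and $\operatorname{tr}M\operatorname{tr}M'$. The second term vanishes, since moments factor over disjoint indices. So the scalar is $c(a,b)\operatorname{tr}MM'$ with $c$ antisymmetric.

The Jacobi identity for $E_{12}(a),E_{23}(b),E_{31}(d)$ gives

$$c(ab,d)=c(a,bd)+c(b,da).$$

In particular $c(1,\cdot)=0$. Take a monomial $v_1\cdots v_n\in A'$ in a fixed basis of $A$, and put $\gamma_j=c(v_j,v_{j+1}\cdots v_nv_1\cdots v_{j-1})$. The identity gives

$$c(v_1\cdots v_j,\ v_{j+1}\cdots v_n)=\gamma_1+\dots+\gamma_j,\qquad\gamma_1+\dots+\gamma_n=0.$$

We can therefore define $\ell$ on the cyclic rotations of the monomial so that its successive differences are the $\gamma_j$. Then $\ell(ab-ba)=c(a,b)$, as required. ∎

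Let $X$ be a matrix over $A'$ with coefficients in a nilpotent commutative algebra of formal parameters. Set

$$\Psi(1+X)=\bigl\langle\exp\bigl((\log(1+X))^\circ\bigr)\bigr\rangle.$$

By the Campbell–Hausdorff formula, $g\mapsto\exp((\log g)^\circ)$ is a group homomorphism.

**Lemma 4.3.** *There is a trace $\tau$ on $\tilde{A'}$ such that, with $\operatorname{Tr}=\operatorname{tr}\otimes\,\tau$,*

$$\log\Psi(1+X)=\operatorname{Tr}\log(1+QX).\tag{4.2}$$

*Proof.* Each homogeneous component of $\log\Psi(1+X)$ is invariant under conjugation by scalar matrices. By the first fundamental theorem of invariant theory, its polarization is a sum over $\sigma\in S_m$ of contractions of matrix indices.

The coefficient of $\sigma$ is the value of the polarization on the matrices $E_{r,\sigma(r)}(a_r)$. The function $\log\Psi$ is additive over disjoint sets of indices, so this coefficient vanishes unless $\sigma$ is a single cycle. The component of degree $m$ is therefore

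$$\frac{(-1)^{m-1}}m\sum_{i_1,\dots,i_m}\tau_m(X_{i_1i_2},X_{i_2i_3},\dots,X_{i_mi_1})$$

for a cyclically symmetric multilinear form $\tau_m$.

For the moment, let $Q$ be a free variable subject to no relation. Define

$$\tau|_{A'}=0,\qquad\tau(a_0Qa_1\cdots Qa_m)=\tau_m(a_1,\dots,a_{m-1},a_ma_0).$$

This is a trace, and (4.2) holds.

For a scalar matrix $Y$ we have $Y^\circ\xi=0$. Thus $\Psi((1+X)(1+sY))=\Psi(1+X)$ when $s^2=0$. The coefficient of $s$ gives

$$\operatorname{Tr}\bigl((1+QX)^{-1}Q(1+X)Y\bigr)=0.$$

In degree $m\ge1$ this reads $\operatorname{Tr}((QX)^m(Q-1)Y)=0$. Take $X=\sum t_rE_{r,r+1}(a_r)$ and $Y=E_{m+1,1}(1)$. We obtain

$$\tau\bigl((Q^2-Q)a_1Qa_2\cdots Qa_m\bigr)=0.$$

So $\tau$ vanishes on the ideal generated by $Q^2-Q$ and descends to $\tilde{A'}$. ∎

**Lemma 4.4.** *We have*

$$\langle\hat X_1\cdots\hat X_m\rangle=\sum_\sigma\prod_{(r_1\dots r_k)}\bigl(-\operatorname{Tr}(X_{r_1}\varepsilon_{r_1r_2}X_{r_2}\cdots X_{r_k}\varepsilon_{r_kr_1})\bigr),\tag{4.3}$$

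*summed over permutations without fixed points.*

*Proof.* Let $t_r^2=0$ and $g=(1+t_1X_1)\cdots(1+t_mX_m)$. The moment $\langle X_1^\circ\cdots X_m^\circ\rangle$ is the coefficient of $t_1\cdots t_m$ in $\Psi(g)$.

Put $\mathbf X=\operatorname{diag}(t_rX_r)$. Let $\mathbf U$ be the $m\times m$ matrix with ones strictly above the diagonal and zeros elsewhere, and let $\mathbf e$ be the column of ones. Then $(\varepsilon_{rs})=\mathbf U-\mathbf eQ\mathbf e^t$, and

$$1-\mathbf X\varepsilon=(1-\mathbf X\mathbf U)\bigl(1+(1-\mathbf X\mathbf U)^{-1}\mathbf X\mathbf eQ\mathbf e^t\bigr),\qquad\mathbf e^t(1-\mathbf X\mathbf U)^{-1}\mathbf X\mathbf e=g-1.$$

The function $\operatorname{Tr}\log$ is additive on products and vanishes on the triangular factor. By cyclicity and (4.2),

$$\log\Psi(g)=\operatorname{Tr}\log(1-\mathbf X\varepsilon).$$

Exponentiating gives (4.3) for the $X_r^\circ$, with fixed points allowed. Subtracting the means removes the fixed points. ∎

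*Proof of Proposition 4.1.* Formula (4.3) gives, for $k\ge2$,

$$\tau(Qa_1Pa_2P\cdots Pa_k)=\langle\hat E_{12}(a_1)\hat E_{23}(a_2)\cdots\hat E_{k1}(a_k)\rangle.\tag{4.4}$$

The right side depends only on the images of the $a_j$ in $A$. Hence $(x,y)=\tau(y^*x)$, computed with lifts to $P\tilde{A'}Q$, is well defined on $\mathcal M$. The trace property gives (i), and (4.3) gives (ii).

By multilinearity it suffices to prove (iii) for words. To a word $x=Pa_1P\cdots Pa_kQ$ attach the operator

$$Y_{ij}(x)=n^{1-k}\sum_{h_1,\dots,h_{k-1}}\hat E_{ih_1}(a_1)\hat E_{h_1h_2}(a_2)\cdots\hat E_{h_{k-1}j}(a_k).$$

Given finitely many pairs $(\sigma,x)$, form the vectors

$$v(\sigma,x)=Y_{1,m+\sigma(1)}(x_1)\cdots Y_{m,m+\sigma(m)}(x_m)\,\xi.$$

Each inner summation index, in each factor of each vector, runs over its own set of $n$ integers. These sets are pairwise disjoint and lie beyond $2m$.

In an inner product of two such vectors, the terms with coinciding inner indices form a fraction $O(1/n)$ of all terms. They are uniformly bounded, since a moment depends only on the pattern of coincidences.

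In every other term, each index occurs once as a row index and once as a column index. Exactly one permutation then contributes to (4.3). The inner indices contribute $P$ and reassemble the words $x_r$ and $y_r^*$. The indices $1,\dots,m$ contribute $P$, and the indices $m+1,\dots,2m$ contribute $-Q$. A cycle of $\sigma'^{-1}\sigma$ thus has weight

$$(-1)^{k-1}\tau(y_{r_1}^*x_{r_1}\cdots y_{r_k}^*x_{r_k}).$$

So (4.1) is a limit of Gram matrices. ∎

## 5. Recovering the Fredholm datum

By (iii) with $m=1$, the form on $\mathcal M$ is nonnegative. Let $\mathcal H$ be the associated Hilbert space. The case $m=2$ gives

$$\|xy^*z\|\le\|x\|\,\|y\|\,\|z\|.\tag{5.1}$$

Hence the ternary product extends to $\mathcal H$, together with its associativity and properties (i) and (iii). Write

$$L(x,y)z=xy^*z=R(y,z)x.$$

The operators $L$ commute with the operators $R$. Also $L(x,y)^\dagger=L(y,x)$ and $R(y,z)^\dagger=R(z,y)$.

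**Lemma 5.1.** *Left multiplication by $P\tilde AP$ and right multiplication by $Q\tilde AQ$ are bounded ∗-actions on $\mathcal H$. The vector $PaQ$ and the operators $PaP$ and $QaQ$ depend continuously on $a\in A$.*

*Proof.* We have $\|PaQ\|=\|\hat E_{12}(a)\xi\|$, which is continuous by Proposition 3.2. For unitary $u$ put $x=Pu^*Q$. Then $(PuP)^*(PuP)=P-xx^*$, so (5.1) gives

$$\|PuPz\|^2\le(1+\|x\|^2)\|z\|^2.$$

Now use (1.1) and the fact that the elements $PaP$ generate $P\tilde AP$. The right action is treated in the same way. ∎

Call a nonzero $e\in\mathcal H$ a *tripotent of sign* $\kappa$ if $ee^*e=\kappa e$.

**Lemma 5.2.** *The squared norm of a tripotent is a positive integer.*

*Proof.* Put $d=\|e\|^2$, and let $c(\sigma)$ be the number of cycles of $\sigma$. Set all $x_r$ and $y_r$ equal to $e$ in (4.1). The function $(-\kappa)^{m-c(\sigma)}d^{c(\sigma)}$ is then positive definite on $S_m$.

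Sum it against the trivial character if $\kappa=1$, and against the sign character if $\kappa=-1$. In both cases we obtain

$$d(d-1)\cdots(d-m+1)\ge0\quad\text{for all }m.$$

This forces $d$ to be an integer. ∎

An *ideal* is a closed subspace of $\mathcal H$ that contains $xy^*z$ whenever it contains one of $x,y,z$. By (i), the orthogonal complement of an ideal is an ideal. A product with factors from both lies in both, so it vanishes.

**Lemma 5.3.** *Let $\mathcal I$ be an ideal on which the product is not identically zero. Then $\mathcal I$ contains a nonzero ideal isomorphic to the space of Hilbert–Schmidt operators $V^-\to V^+$, with*

$$(x,y)=d\operatorname{Tr}y^\dagger x,\qquad xy^*z=\kappa\,xy^\dagger z,\tag{5.2}$$

*where $d$ is a positive integer and $\kappa=\pm1$. This ideal is stable under the actions of Lemma 5.1, which are induced by ∗-representations on $V^+$ and $V^-$.*

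*Proof. Step 1: a tripotent exists.* We have $L(x,x)^2=L(xx^*x,x)$. If $xx^*x$ vanished for all $x\in\mathcal I$, then $L(x,x)$ would vanish, and by polarization so would the product. Choose $x$ with $xx^*x\ne0$ and put $L=L(x,x)$.

For a real polynomial $f$, the vector $y=f(L)x$ satisfies $yy^*y=Lf(L)^3x$. By (5.1) this extends to bounded Borel functions $f$. Choose a compact interval $\Delta$ that avoids $0$ and has positive mass for the spectral measure of $x$. Then $f(t)=|t|^{-1/2}1_\Delta(t)$ gives a tripotent.

*Step 2: a minimal tripotent.* By Lemma 5.2 we can choose a tripotent $e\in\mathcal I$ with the least value of $d=\|e\|^2$. Let $\kappa$ be its sign. The operators $\kappa L(e,e)$ and $\kappa R(e,e)$ are commuting orthogonal projections. Denote their ranges by $V'$ and $V^+$.

The space $\mathcal C=V'\cap V^+$ is a ∗-algebra with unit $e$ under the operations

$$x\circ y=\kappa xe^*y,\qquad x^\#=\kappa ex^*e.$$

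Left multiplication is a faithful ∗-representation of it, and $xy^*z=\kappa\,x\circ y^\#\circ z$ on $\mathcal C$.

Suppose $\mathcal C\ne\mathbb Ce$. Left multiplication by some self-adjoint element then has a nontrivial spectral projection $\Pi$. This projection commutes with right multiplications, so it is left multiplication by $f=\Pi e$. It follows that $f=f\circ f=f^\#$. Thus $f$ is a tripotent with $\|f\|^2<d$, a contradiction. Hence $\mathcal C=\mathbb Ce$.

*Step 3: the ideal.* For $u,u'\in V^+$ and $v,v'\in V'$, the elements $eu'^*u$ and $vv'^*e$ lie in $\mathcal C$. Pairing them with $e$ gives

$$eu'^*u=\kappa d^{-1}(u,u')\,e,\qquad vv'^*e=\kappa d^{-1}(v,v')\,e.\tag{5.3}$$

Put $u\boxtimes v=\kappa ue^*v$. From (5.3) and (i),

$$(u\boxtimes v,\ u'\boxtimes v')=d^{-1}(u,u')(v,v'),$$

$$(u_1\boxtimes v_1)(u_2\boxtimes v_2)^*(u_3\boxtimes v_3)=\kappa d^{-2}(v_1,v_2)(u_3,u_2)\;u_1\boxtimes v_3.$$

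Divide the inner products of $V^+$ and $V'$ by $d$, and put $V^-=\overline{V'}$. The closed span of the elements $u\boxtimes v$ then has the form (5.2).

Left multiplications preserve $V^+$ and right multiplications preserve $V'$. Moreover,

$$x(u\boxtimes v)^*z=\kappa\,(xv^*e)\boxtimes(eu^*z).$$

These facts show that the span is an ideal and give the last assertion. ∎

Take a maximal orthogonal family of such ideals $\mathcal H_s$. We obtain

$$\mathcal H=\Gamma\oplus\bigoplus_s\mathcal H_s,\tag{5.4}$$

where every product with a factor in $\Gamma$ vanishes. The objects attached to $\mathcal H_s$ are denoted by $e_s,d_s,\kappa_s,V_s^\pm$.

**Proposition 5.4.** *There is exactly one $\omega\in\Omega(A)$ with $(\cdot,\cdot)_\omega=(\cdot,\cdot)$.*

*Proof. Existence.* Decompose

$$\tilde A=P\tilde AP\oplus\mathcal M\oplus\mathcal M^*\oplus Q\tilde AQ.$$

Define $\pi_s$ on $V_s^+\oplus V_s^-$ as follows. On the two diagonal corners use the representations of Lemma 5.3. For $x\in\mathcal M$, let $\pi_s(x)$ be its component $x_s$ in (5.4), and put $\pi_s(x^*)=\kappa_sx_s^\dagger$. By (5.2), $\pi_s$ is a homomorphism.

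Let $\pi_F$ be the direct sum of $d_s$ copies of each $\pi_s$ with $\kappa_s=1$. Define $\pi_B$ in the same way from those with $\kappa_s=-1$. Lemma 5.1 gives the required continuity.

The elements $xy^*$ act by zero on the left of $\Gamma$, and the elements $x^*y$ act by zero on the right. Hence $a\mapsto PaP$ and $a\mapsto QaQ$ make $\Gamma$ a Hilbert bimodule. The identity

$$PabQ=PaP\cdot PbQ+PaQ\cdot QbQ$$

shows that the $\Gamma$-component $\delta(a)$ of $PaQ$ is a derivation.

The datum is reduced because $\mathcal M$ is dense in $\mathcal H$. Its form is $(\cdot,\cdot)$ by (5.2) and (5.4).

*Uniqueness.* Let $\omega$ be any reduced datum with this form. Then $x\mapsto(\pi_F(x),\pi_B(x),\delta x)$ extends to an isometric embedding of $\mathcal H$. It respects the product and both actions.

The operator $L(x,x)$ is nonnegative on the first summand, nonpositive on the second, and zero on the third. Its spectral projections, applied to $x$, separate the three components of $x$. So $\mathcal H$ is the direct sum of its three projections. The third is the annihilator $\Gamma$ of the product, and this recovers $\delta$.

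Each $\mathcal H_s$ lies in the summand of sign $\kappa_s$, where $e_s$ is a partial isometry of rank $d_s$. Let $Z_s$ be its initial space. By (5.3), the maps

$$u\otimes\zeta\mapsto u\zeta,\qquad\bar v\otimes\zeta\mapsto v^\dagger e_s\zeta$$

embed $(V_s^+\oplus V_s^-)\otimes Z_s$ isometrically in the corresponding module of $\omega$. They intertwine the actions of $\tilde A$. The images for different $s$ are orthogonal, because mixed products vanish. They span a dense subspace, because $\omega$ is reduced. Thus $\omega$ is the datum constructed above. ∎

## 6. Proof of the classification theorem

We now prove Theorem 2.5. We saw in §2 that each $T_\omega$ is irreducible, local and spherical.

*Surjectivity.* Given $(T,\xi)$, take $\omega$ from Proposition 5.4. By Proposition 4.1(ii) and Lemma 2.4, the representations $T$ and $T_\omega$ have the same moments. The map

$$\hat X_1\cdots\hat X_m\xi\mapsto\hat X_1\cdots\hat X_m\xi_\omega$$

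is therefore an isometry between the spans $\mathcal V$ and $\mathcal V_\omega$ of these vectors, and it intertwines the generators.

The vectors of $\mathcal V_\omega$ are analytic for every $\hat X$. Hence so are those of $\mathcal V$. By Nelson's theorem [Nel], the restriction of a self-adjoint generator $\hat X$ to $\mathcal V$ is essentially self-adjoint in $\overline{\mathcal V}$, and likewise for $\mathcal V_\omega$.

Both closures are therefore invariant under the groups $e^{it\hat X}$, and the isometry intertwines these groups. The elements $e^{itX}$ generate $G$, and the two spherical vectors are cyclic. Thus $T$ is equivalent to $T_\omega$.

*Injectivity.* Equivalent representations have the same moments. By (2.2), the moments determine $(x,PaQ)_\omega$ for all words $x$ and all $a$. The identity $(x,by)_\omega=(b^*x,y)_\omega$, for $b\in P\tilde AP$, then determines the whole form. Proposition 5.4 recovers $\omega$. ∎

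**Corollary 6.1.** *The irreducible spherical linear representations of $(G,K)$ are the continuous linear lifts of the $T_\omega$ in which $K$ fixes the vacuum. Two of them have the same $\omega$ if and only if they differ by a one-dimensional character of $G$ that is trivial on $K$.*

## 7. The case of a C\*-algebra

Let $A$ be a unital C\*-algebra. We define three families of functions on $G$. In the formulas, $g\in G(N)$, and a subscript $N$ denotes the tensor product with the identity matrix. The values do not depend on the choice of $N$.

**The Gaussian family.** For a vector $C$ in a Hilbert bimodule, put

$$\psi_\Gamma(g)=\exp\bigl[(gC_Ng^{-1},C_N)-\|C_N\|^2\bigr].\tag{7.1}$$

**The bosonic family.** Let $\pi_0,\pi_1$ be unital ∗-representations of $A$ in Hilbert spaces $V_0,V_1$. For a Hilbert–Schmidt operator $W:V_0\to V_1$ with $\|W\|<1$, put

$$\psi_B(g)=\frac{\det(1-W^\dagger W)^N}{\det\bigl(1-W_N^\dagger\,\pi_1(g)\,W_N\,\pi_0(g)^{-1}\bigr)}.\tag{7.2}$$

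**The fermionic family.** Take another pair $\pi_0,\pi_1$ and any Hilbert–Schmidt operator $Z:V_0\to V_1$. Choose orthonormal systems $v_1,\dots,v_p\in\ker Z^\dagger$ and $f_1,\dots,f_q\in\ker Z$, and put

$$\zeta=v_1\wedge\dots\wedge v_p\wedge\bar f_1\wedge\dots\wedge\bar f_q\wedge\exp Z\ \in\ \Lambda(V_1\oplus\overline{V_0}).$$

Let $\psi_F$ be the normalized matrix coefficient of $\zeta^{\otimes N}$ in the natural representation of $G(N)$ on $\Lambda\bigl((V_1\otimes\mathbb C^N)\oplus\overline{V_0\otimes\mathbb C^N}\bigr)$. An element $k\in U(N)$ multiplies this vector by $(\det k)^{p-q}$. When $p=q=0$,

$$\psi_F(g)=\frac{\det\bigl(1+Z_N^\dagger\,\pi_1(g)\,Z_N\,\pi_0(g)^{-1}\bigr)}{\det(1+Z^\dagger Z)^N}.\tag{7.3}$$

**Theorem 7.1.** *The extreme spherical functions of $(G,K)$ are exactly the products*

$$\psi=\chi_0\,\psi_F\,\psi_B\,\psi_\Gamma,$$

*where $\chi_0:G\to U(1)$ is a continuous homomorphism whose restriction to $K$ is $\det^{\,q-p}$.*

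*Proof.* The functions (7.1) and (7.2) are the normalized matrix coefficients of $\exp C_N$ and $\exp W_N$ in symmetric Fock spaces, on which $G(N)$ acts linearly. Each product in the theorem is thus continuous, positive definite, $K$-biinvariant and multiplicative. By Proposition 1.3 it is extreme.

Conversely, let $\omega$ be the datum of an irreducible spherical representation. The unitary group of $A$ is bounded and spans $A$. We use the Ryll-Nardzewski theorem [RN] in the following form: a uniformly bounded group of affine maps of a Hilbert space fixes a point in the closed convex hull of any bounded orbit.

*The derivation.* The action $v\mapsto uvu^{-1}+\delta(u)u^{-1}$ has bounded orbits. A fixed point $-C$ gives $\delta(a)=aC-Ca$. Conjugation by the Weyl operator of $C_N$ turns the Fock representation into the linear one and the vacuum into a multiple of $\exp C_N$. This gives (7.1).

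*The module of sign $+1$.* The operators $\pi(u)Q\pi(u)^{-1}$ stay at bounded Hilbert–Schmidt distance from $Q$. So there is a self-adjoint $S$ commuting with $\pi(A)$ such that $S-Q$ is Hilbert–Schmidt.

Put $Q_0=1_{(1/2,\infty)}(S)$. The operator $S^2-S$ is Hilbert–Schmidt, and $|t-1_{(1/2,\infty)}(t)|\le2|t^2-t|$. Hence $Q-Q_0$ is Hilbert–Schmidt.

Let $V_0$ and $V_1$ be the range and the kernel of $Q_0$. Choose orthonormal bases $v_i$ of $V^-\cap V_1$ and $f_j$ of $V^+\cap V_0$. These spaces are finite-dimensional. The rest of $V^-$ is the graph of a Hilbert–Schmidt operator $Z$ over the orthogonal complement of the $f_j$ in $V_0$.

For each $N$, the Fock representations for $Q$ and $Q_0$ are equivalent. In the second one the group acts linearly, and the $Q$-vacuum is proportional to $\zeta^{\otimes N}$; see [PS, Chapter 10]. This gives $\psi_F$.

*The module of sign $-1$.* The operators

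$$\pi(u)^\dagger\pi(u)-1=J\pi(u)^{-1}[J,\pi(u)]$$

are bounded in Hilbert–Schmidt norm. So the action $D\mapsto\pi(u)^\dagger D\pi(u)$ has a positive invertible fixed point $D$ with $D-1$ Hilbert–Schmidt.

The operator $D^{-1}J$ commutes with $\pi(A)$. It is invertible, and it is self-adjoint for the inner product $(D\cdot,\cdot)$. Its negative and positive spectral subspaces $V_0,V_1$ are invariant, $J$-orthogonal and uniformly definite. With the inner products $\mp(J\cdot,\cdot)$ they carry ∗-representations of $A$.

The Riesz integral shows that the projection onto $V_0$ differs from $Q$ by a Hilbert–Schmidt operator. Hence $V^-$ is the graph of a Hilbert–Schmidt operator $W:V_0\to V_1$ with $\|W\|<1$. Changing the polarization as before gives (7.2).

Thus $\psi_F\psi_B\psi_\Gamma$ is the vacuum coefficient of a linear lift of $T_\omega$. The given representation is another lift, so the two differ by a continuous character $\chi_0$. The restriction of $\chi_0$ to $K$ is forced by the invariance of $\xi$. ∎

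## 8. Two extensions of Voiculescu's formula

We first take $A=\mathbb C^n$. A *system* $\mathbf B$ consists of a Hilbert space, orthogonal projections $q_1,\dots,q_n$ with sum $1$, and nonnegative trace class operators $B_1,\dots,B_n$. For $U_1,\dots,U_n\in U(N)$ put

$$D_\pm(\mathbf B;U)=\frac{\det\bigl(1\pm\sum_{i,j}B_iq_j\otimes U_iU_j^{-1}\bigr)}{\det\bigl(1\pm\sum_iB_i\bigr)^N}.$$

**Theorem 8.1.** *The extreme spherical functions of $(U(\infty)^n,\operatorname{diag}U(\infty))$ are exactly*

$$\prod_i(\det U_i)^{m_i}\cdot\exp\Bigl(\sum_{i\ne j}\gamma_{ij}\operatorname{tr}(U_iU_j^{-1}-1)\Bigr)\cdot\frac{D_+(\mathbf B;U)}{D_-(\mathbf B';U)}.$$

*Here the $m_i$ are integers with sum zero, $\gamma_{ij}\ge0$, and $\mathbf B,\mathbf B'$ are systems with $\|\sum_iB_i'\|<1$.*

*Proof.* A representation of $\mathbb C^n$ has an orthonormal eigenbasis. Choose such bases in $V_0$ and $V_1$. Some coefficient of $\zeta$ in the resulting monomial basis is nonzero. The subspace $V^-$ is then a graph over the corresponding coordinate subspace, which is invariant and differs from $V_0$ by finitely many basis vectors. Using it as $V_0$, we may assume $p=q=0$.

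Let $p_i$ and $q_j$ be the images of the minimal idempotents under $\pi_1$ and $\pi_0$. Formula (7.3) becomes $D_+$ with $B_i=Z^\dagger p_iZ$. Every system arises in this way, from the column $Z=(B_i^{1/2})_i$. In the same way (7.2) becomes $1/D_-$.

In (7.1), the numbers $\gamma_{ij}$ are the squared norms of the components of $C$. The continuous one-dimensional characters of $U(\infty)^n$ are the products of powers of the determinants. ∎

Next we consider characters in the sense of [Ol2], that is, continuous, central, positive definite, normalized functions.

**Theorem 8.2.** *Let $A$ be a unital C\*-algebra. The extreme characters of $G(A)$ are exactly the functions*

$$\chi_0(g)\,e^{\tau^+(g-1)+\tau^-(g^{-1}-1)}\,\frac{\prod_i\det\bigl(1+\beta_i(\rho_i(g)^{s_i}-1)\bigr)}{\prod_j\det\bigl(1-\alpha_j(\rho_j'(g)^{s_j'}-1)\bigr)}.$$

*Here:*

- *$\chi_0$ is a continuous one-dimensional character;*
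- *$\tau^\pm$ are finite positive traces on $A$, extended to matrices;*
- *$\rho_i,\rho'_j$ are finite-dimensional irreducible ∗-representations of $A$, and $s_i,s_j'=\pm1$;*
- *$0<\beta_i\le\frac12$, $\alpha_j>0$, and $\sum\beta_i\dim\rho_i+\sum\alpha_j\dim\rho'_j<\infty$.*

*Proof.* A character $\chi$ is extreme if and only if $\chi(gh^{-1})$ is an extreme spherical function on $G(A\oplus A)$. The listed functions are multiplicative characters, so they are extreme.

Conversely, take the reduced datum over $A\oplus A$ of an extreme character. The spherical vector is fixed by the diagonal copy of $G(A)$. Hence $\hat E_{12}(a,a)\xi=0$ for all $a$. So $Q$ commutes with the diagonal copy of $A$ in both modules, and $\delta$ vanishes on that copy. Put $p=(1,0)$.

The vectors $C_+=p\,\delta(p)(1-p)$ and $C_-=(1-p)\,\delta(p)\,p$ commute with the diagonal copy of $A$, and $\delta=[\,\cdot\,,C_+-C_-]$. Formula (7.1) gives the exponential factor, with $\tau^\pm(a)=((a,a)C_\pm,C_\pm)$.

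In a module of sign $\kappa$, put $x=P\pi(p)Q$ and $y=Q\pi(p)Q$. Then

$$y-y^2=\kappa x^\dagger x,\qquad P\pi(p)Px=x(1-y).$$

Since the module is reduced, $x$ is injective with dense range. The operator $x^\dagger x$ is of trace class. So $V^-$ is the orthogonal sum of finite-dimensional eigenspaces of $y$. The eigenvalues $t$ satisfy $\kappa t(1-t)>0$, and $\sum|t(1-t)|<\infty$ with multiplicities counted.

Each eigenspace is a sum of irreducible representations $\rho$ of the diagonal copy of $A$. Accordingly, the module is a sum of pieces $\mathbb C^2\otimes\rho$. In each piece take $V_0=\ker\pi(p)$ if $t\le\frac12$, and $V_0=\operatorname{ran}\pi(p)$ if $t>\frac12$. At the element $(g,1)$, formulas (7.2) and (7.3) then give the factors

$$\det\bigl(1+t(\rho(g)-1)\bigr)^\kappa\quad(t\le\tfrac12),\qquad\det\bigl(1+(1-t)(\rho(g)^{-1}-1)\bigr)^\kappa\quad(t>\tfrac12).$$

These are the factors in the statement, and the summability condition follows. The remaining character in Theorem 7.1 is trivial on the diagonal, so it has the form $\chi_0(gh^{-1})$. ∎

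For $A=\mathbb C$ this is (0.1), with the parameters $\beta>\frac12$ rewritten by means of a power of the determinant. This is not a new proof of (0.1), which was used in §3.

## 9. Conclusion: harmonic analysis over an algebra

For the pair $(G(A),U(\infty))$, the space $\Omega(A)$ of reduced Fredholm data takes over the role that the Voiculescu parameters play in [Ol2]. We have determined this dual object, but we have not computed any new spectral measure on it. For algebras that are not C\*-algebras, our classification is one of projective representations, and we have not made explicit which of them lift to linear ones.

The first open case of harmonic analysis is $U(\infty)^3$. Tensor products of the representations $T_{z,w}$ of [Ol2], attached to pairs of factors, decompose over products of Voiculescu characters in the variables $U_iU_j^{-1}$. They do not involve the noncommuting parameters of Theorem 8.1. This leads to the following problem.

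*Construct natural representations of $U(\infty)^n$ whose spectrum contains systems with noncommuting operators $B_i$, and describe their spectral measures on $\Omega(\mathbb C^n)$.*
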